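\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{Iterated moduli spaces need not become rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapranov predicted that if one starts with a smooth variety of dimension $d$ and repeatedly passes to the moduli space of its deformations, then a rigid space is reached after $d$ steps. Hacking proved this for curves. We show that the prediction fails for every $d\geq 5$, and that no number of steps suffices. We deduce this from a global Murphy's law in fixed dimension: every connected projective scheme defined over a number field is a connected component of the moduli stack of smooth polarized $d$-folds.
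\end{abstract}
\maketitle

\section{Introduction}

A moduli space is itself a geometric object, and it can be deformed in turn. Let $X^{(0)}$ be a smooth variety of dimension $d$, and let $X^{(i+1)}$ be the moduli space of deformations of $X^{(i)}$. Kapranov \cite{Kap} proposed to view $X^{(i)}$ as a non-abelian $i$-th cohomology group of $X^{(0)}$, and accordingly predicted that $X^{(d)}$ is rigid (see the introduction of \cite{Hac}). For $d=1$ this is Hacking's theorem that the stacks $\overline{\cM}_{g,n}$ have no infinitesimal deformations \cite{Hac}. We show that the prediction is false in higher dimension.

Kapranov's statement is informal, because forming a moduli space usually involves a stability condition and a compactification. Our examples require neither. Let $\cM_d$ be the stack of \emph{all} smooth polarized $d$-folds (see Definition \ref{def:stack}). We call a scheme $Z$ \emph{the moduli space of} $(X,L)$ if the connected component of $\cM_d$ containing $(X,L)$ is isomorphic to $Z$. Then $Z$ is a fine moduli space, and every polarized manifold deformation equivalent to $(X,L)$ appears in it exactly once. Our first theorem gives arbitrarily long chains of such spaces.

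\begin{theorem}[see Section \ref{sec:consequences}]\label{main1}
For all $d\geq 5$ and $r\geq 1$ there are smooth projective varieties $X^{(0)},\dots,X^{(r)}$ of dimension $d$, with ample line bundles $L^{(i)}$, such that
\begin{enumerate}
\item $X^{(i+1)}$ is the moduli space of $(X^{(i)},L^{(i)})$ for every $i<r$, and
\item $\dim H^1(X^{(i)},\Theta_{X^{(i)}})=d$ for every $i\leq r$.
\end{enumerate}
In particular, for $r\geq d$ the variety $X^{(d)}$ is not rigid.
\end{theorem}

Here $\Theta$ is the tangent sheaf. The chains are built backwards, using our second result.

\begin{theorem}[see Theorem \ref{thm:open} and Theorem \ref{thm:closed}]\label{main2}
Let $d\geq5$, and let $Z$ be a connected projective scheme defined over $\Qbar$. Then $Z$ is isomorphic to a connected component of $\cM_d$. The corresponding family over $Z$ is a universal deformation of each of its fibers, also when the polarization is forgotten.
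\end{theorem}

The scheme $Z$ may be reducible or non-reduced. The condition on its field of definition is needed because $\cM_d$ is defined over $\bQ$.

Theorem \ref{main2} belongs to a line of universality results. Vakil \cite{Vak} showed that every singularity of finite type over $\mathbb Z$ occurs on the moduli space of surfaces of general type; this is a local statement, and it holds up to smooth factors. B\"ohning, Graf von Bothmer and Pignatelli \cite{BBP} obtained a double point without smooth factors, and Bragg and Lieblich \cite{BL} realized all Deligne--Mumford gerbes over finitely generated fields as residual gerbes. Among global statements, Reineke \cite{Rei} proved that every projective variety is a quiver Grassmannian, and Koll\'ar \cite{Kol} realized every smooth toric variety as a moduli space of polarized manifolds. These two theorems place no bound on the size of the objects parametrized. For Kapranov's question the bound is the essential point, since a chain in which the dimension drops at each step is consistent with his prediction. In Theorem \ref{main2} the dimension $d$ is independent of $Z$.

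Our varieties are $\bP^2$-bundles. Theorem \ref{main2} has no analogue for the stack of canonically polarized manifolds, because smooth families of these over $\bP^1$ are isotrivial \cite{VZ}. We do not decide Kapranov's question for $d=2,3,4$, or for varieties of general type.

\subsection*{Method of proof of Theorem \ref{main2}}
A vector bundle filtered by three line bundles has two extension classes, whose cup product vanishes. As in \cite{Rei}, we write $Z$ by bilinear equations. In Section \ref{sec:cup} we realize these equations as a cup product for $\bQ$-divisors on a rational surface, with fractional parts supported on lines.

In Section \ref{sec:base} we place these lines in a rigid arrangement by von Staudt's constructions (compare \cite{Par,Vak}). We pass to a Galois cover branched along it, following Hirzebruch \cite{Hir}, and the $\bQ$-divisors become equivariant line bundles as in \cite{Bis}. Beauville's device of multiplying by rigid curves (see \cite{Cat}) makes the group action free. The quotient is a rigid manifold $Y$ of dimension $d-2$. In Section \ref{sec:family} we show that $Z$ parametrizes $\bP^2$-bundles over $Y$ and is open in $\cM_d$.

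The remaining difficulty is that such bundles degenerate to split ones. In Section \ref{sec:closed} we exclude all unwanted limits by the choice of polarization. We blow up many points on one line, and give very small degree to every component of its total transform. Ampleness of a limit then acts as a semistability condition, and a variant of Langton's argument \cite{Lan} identifies the limit.

\section{Definitions and preliminary results}

We work over $\bC$. Points and lines defined over $\Qbar$ are called \emph{algebraic}.

\begin{definition}\label{def:stack}
The stack $\cM_d$ parametrizes smooth proper families with connected fibers of dimension $d$, together with a fiberwise ample section of the relative Picard space. It is algebraic, locally of finite type, and defined over $\bQ$.
\end{definition}

For a vector bundle $\cE$ we write $\bP(\cE)$ for the bundle of rank one quotients, and $\xi$ for its tautological line bundle. If $H$ is a $\bQ$-divisor on the base, the twisted bundle $\cE\langle H\rangle$ is called nef or ample when $\xi+H$ is so. We use the following facts from \cite[Sections 6.2 and 6.4]{Laz}.
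\begin{enumerate}
\item Nefness can be tested on curves and is preserved by extensions. Twisting a nef bundle by an ample class makes it ample.
\item On a smooth curve, a semistable twisted bundle of degree zero is nef.
\item Exterior powers, quotients and finite pullbacks of ample twisted bundles are ample.
\end{enumerate}

Let a finite group $\Gamma$ act on a smooth projective scheme $T$, with smooth connected quotient $\tau:T\to S$. If $\Delta$ is a $\bQ$-divisor on $S$ and $\tau^*\Delta$ is integral, then $\cO_T(\tau^*\Delta)$ is an equivariant line bundle whose invariant direct image is $\cO_S(\lfloor\Delta\rfloor)$. Hence
\begin{equation}\label{eq:floor}
H^j(T,\cO_T(\tau^*\Delta))^\Gamma=H^j(S,\cO_S(\lfloor\Delta\rfloor)).
\end{equation}
If $T$ is connected and the action is faithful, then every equivariant line bundle has an invariant rational section, and so is of this form.

Our groups come from the following consequence of Macbeath's classification of generating triples, applied to the traces of a hyperbolic triangle group reduced modulo $q$.

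\begin{theorem}[\cite{Mac}]\label{thm:mac}
Let $e_1,e_2,e_3\geq7$. For every sufficiently large prime $q\equiv1 \pmod{2e_1e_2e_3}$, the group $\mathrm{PSL}_2(\mathbb F_q)$ is generated by three elements of orders $e_1,e_2,e_3$ whose product is $1$.
\end{theorem}

\section{$Z$ as the zero locus of a cup product}\label{sec:cup}

From now on $Z$ is as in Theorem \ref{main2}. We first present it by bilinear forms of a special shape, and then interpret these forms cohomologically. Let $x_1,x_2$ be coordinates on $\mathbb A^2\subset\bP^1\times\bP^1$. Given integers $a_1,a_2$, let $P_i$ be the space of polynomials in $x_i$ of degree at most $a_i$. We regard $H^0(\cO(a_1,a_2))=P_1\otimes P_2$ as the space of bilinear forms on $P_1^\vee\times P_2^\vee$.

\begin{lemma}\label{lem:bilinear}
There are integers $a_1\geq a_2\geq2$, a finite set $\Pi_3\subset\mathbb A^2$ of algebraic points with ideal sheaf $\cI$ on $\bP^1\times\bP^1$, and proper subspaces $W_i\subset P_i^\vee$ defined over $\Qbar$, such that:
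\begin{enumerate}
\item $H^1(\cI(a_1,a_2))=0$;
\item $Z$ is isomorphic to the scheme of pairs of lines in $W_1$ and $W_2$ on which all forms in $H^0(\cI(a_1,a_2))$ vanish;
\item the annihilator of $W_i$ in $P_i$ is spanned by polynomials with $a_i$ distinct roots.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Qbar$. Embed $Z$ in some $\bP^N$, $N\geq1$, as a scheme cut out by quadrics, and let $W$ be the underlying vector space. The diagonal copy of $Z$ in $\bP^N\times\bP^N$ is cut out by bilinear forms $\beta_1,\dots,\beta_s$ on $W\times W$, which include the equations of the diagonal. Repeating forms, we assume $s\geq N+2$.

For $e\gg0$ choose general curves $f_k=b_k(x_1)+c_k(x_1)x_2$ of bidegree $(e,1)$, where $1\leq k\leq s$. They meet transversally, in affine points, and no three are concurrent. Let $\Pi_3$ be the set of intersection points. Put $a_1=(s-1)e$, $a_2=s-1$ and $g_k=\prod_{j\neq k}f_j$. The $g_k$ generate $\cI(a_1,a_2)$, and the relations $f_kg_k=f_1g_1$ give the Hilbert--Burch resolution
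\[
0\to\cO(-e,-1)^{s-1}\to\cO^{s}\to\cI(a_1,a_2)\to0 .
\]
Since $\cO(-e,-1)$ has no cohomology, (1) holds and the $g_k$ are a basis of $H^0(\cI(a_1,a_2))$.

Write $g_k=\sum_j g_{kj}(x_1)x_2^j$. As polynomials in the symbols $b_k,c_k$, the $s^2$ coefficients $g_{kj}$ are nonzero sums of squarefree monomials, and no monomial occurs in two of them. They therefore remain linearly independent when we substitute $b_k=x_1^{2^{2k}}$ and $c_k=x_1^{2^{2k+1}}$. So they are independent for general $f_k$ and large $e$, and we may assume that they do not span $P_1$.

Since $a_2\geq N+1$, we can embed $W$ in $P_2^\vee$ inside the annihilator of a polynomial with $a_2$ distinct roots. Call the image $W_2$. The map $\Qbar^s\otimes W\to P_1$ sending the $k$-th basis vector tensored with $v$ to $g_k(\,\cdot\,,v)$ is injective and not surjective. Choose $\phi_0\in P_1$ outside its image, with $a_1$ distinct roots. There is then a linear map $\iota:W\to P_1^\vee$ such that
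\[
g_k(\iota(u),v)=\beta_k(u,v),\qquad \iota(u)(\phi_0)=0
\]
for all $u,v,k$. The equations of the diagonal show that $\iota$ is injective, so (2) holds with $W_1=\iota(W)$. Having $a_i$ distinct roots is an open condition, and it is satisfied by one element of each annihilator. This gives (3).
\end{proof}

\begin{notation}\label{not:surface}
For $i=1,2$, fix a spanning set as in (3). To each polynomial $\phi$ in it we attach a general algebraic line parallel to the $x_i$-axis, and we mark the $a_i$ points of this line where $\phi(x_i)=0$. Let $\gamma_i$ be the number of these lines and $\Pi_i$ the set of marked points. Let $\Sigma\subset\bP^2$ consist of $\Pi_1\cup\Pi_2\cup\Pi_3$ and the two points at infinity of the axes, and let $S_0$ be the blow up of $\bP^2$ along $\Sigma$. On $S_0$ we write:
\begin{itemize}
\item $\ell$ for the pullback of the class of a line;
\item $F_i$ for a general fiber of $x_i:S_0\to\bP^1$;
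\item $G_i$ for the sum of the strict transforms of the $\gamma_i$ lines;
\item $E_p$ for the exceptional curve over $p$, and $E(\Pi)=\sum_{p\in\Pi}E_p$.
\end{itemize}
Finally, for $i=1,2$ we put
\[
A_i^\circ=-(a_i+2)F_i+E(\Pi_i)+E(\Pi_3).
\]
\end{notation}

\begin{lemma}\label{lem:cohomology}
We have $H^1(S_0,A_1^\circ+A_2^\circ)=0$ and $H^1(S_0,A_i^\circ)=P_i^\vee$. The natural map identifies $H^1(S_0,A_i^\circ-G_i)$ with $W_i$. The cup product
\[
W_1\otimes W_2\to H^2(S_0,A_1^\circ+A_2^\circ)
\]
is given by the bilinear forms defining $Z$.
\end{lemma}

\begin{proof}
The morphism $\mu=(x_1,x_2):S_0\to\bP^1\times\bP^1$ contracts the strict transform $E_\infty$ of the line at infinity and the curves over $\Pi_1\cup\Pi_2\cup\Pi_3$. These are disjoint $(-1)$-curves. Adding a reduced sum of them to a pullback does not change $R\mu_*$. Hence $H^1(A_i^\circ)=H^1(\bP^1,\cO(-a_i-2))=P_i^\vee$. Moreover
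\[
K_{S_0}-A_1^\circ-A_2^\circ\sim\mu^*\cO(a_1,a_2)+E_\infty-E(\Pi_3)
\]
has derived direct image $\cI(a_1,a_2)$. By Serre duality, $H^1(A_1^\circ+A_2^\circ)=0$ and $H^2(A_1^\circ+A_2^\circ)=H^0(\cI(a_1,a_2))^\vee$. The cup product is the K\"unneth isomorphism $P_1^\vee\otimes P_2^\vee\cong H^2(\cO(-a_1-2,-a_2-2))$, followed by the restriction of functionals to $H^0(\cI(a_1,a_2))$.

The components of $G_i$ are disjoint. On the one attached to $\phi$, the divisor $A_i^\circ$ restricts to $\cO_{\bP^1}(-a_i-2)(\operatorname{div}\phi)$, of degree $-2$. This bundle has no sections, and the restriction map on $H^1$ is evaluation at $\phi$. So $H^1(A_i^\circ-G_i)$ is the common kernel of these evaluations, which is $W_i$.
\end{proof}

We now add fractional parts. They serve to impose the conditions $G_i$ on each factor but not on the product, and to kill all extensions in the opposite direction.

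Let $D$ be the sum of the strict transforms of $n$ general algebraic lines through each point of $\Sigma$. Then $G_1+G_2+D$ has simple normal crossings. Fix a rational number $\theta$ with $0<\theta<1/(2\gamma_1+2\gamma_2)$, and set
\begin{align*}
A_1&=A_1^\circ+\theta(G_2-G_1)+\alpha_1D,\\
A_2&=A_2^\circ+\theta(G_1-G_2)+\alpha_2D,\qquad A_3=A_1+A_2.
\end{align*}
The rational numbers $\alpha_i$ are determined by the conditions $A_1\cdot\ell=A_2\cdot\ell=-\theta/2$. Thus
\begin{equation}\label{eq:alpha}
a_i+1<\alpha_i\,n\,|\Sigma|<a_i+3 .
\end{equation}

\begin{proposition}\label{prop:divisors}
For $n\gg0$ the following hold.
\begin{enumerate}
\item $\lfloor A_i\rfloor=A_i^\circ-G_i$ for $i=1,2$, and $\lfloor A_3\rfloor=A_1^\circ+A_2^\circ$. The fractional parts of the coefficients of $A_1$ and $A_2$ are at most $1-\theta$.
\item $H^1(S_0,\lfloor-A_i\rfloor)=0$ for $i=1,2,3$.
\item Each of the six divisors $\pm A_i$ has negative degree on one of the nef classes $\ell,F_1,F_2$.
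\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:alpha} we have $0<\alpha_i<1/2$ for large $n$, which gives (1).

The class $\sum_{p\in\Sigma}(\ell-E_p)$ is ample, because the projections from the points of $\Sigma$ together contract no curve. The divisor $D$ is linearly equivalent to $n$ times this class. Each $\lceil A_i\rceil$ is the sum of $D$ and a divisor independent of $n$, so it is ample for large $n$. Now (2) is Kodaira vanishing.

Each $A_i$ is negative on $\ell$. Since $D\cdot F_i=n(|\Sigma|-1)\geq\frac34n|\Sigma|$, inequality \eqref{eq:alpha} gives
\[
A_i\cdot F_i>-\tfrac12+\tfrac34(a_i+1)>0\quad(i=1,2),
\]
and $A_3\cdot F_1>-(a_2+2)+\tfrac34(a_1+a_2+2)>0$. This proves (3).
\end{proof}

We fix such an $n$ for the rest of the paper.

\section{Construction of a rigid base via line arrangements}\label{sec:base}

The input of this section is a finite set of algebraic points and lines in $\bP^2$, together with integers $m\geq7$ and $d\geq5$. A point is \emph{multiple} for an arrangement if at least three of its lines pass through it.

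\begin{lemma}\label{lem:staudt}
There is an arrangement containing the given lines such that:
\begin{enumerate}
\item the given points are multiple, and every line contains at least two multiple points;
\item at least two points lie on four or more lines;
\item every first order deformation of the lines and multiple points that preserves their incidences is induced by a projective transformation.
\end{enumerate}
\end{lemma}

\begin{proof}
Add algebraic points so that each given line contains two given points. Choose affine coordinates $(u,v)$ over $\Qbar$ whose chart contains all of them. Start a finite set $\Lambda\subset\Qbar$ with $0,\pm1$ and the values of $u$, $v$ and $v-u$ at the given points. For each such value $c$, choose an irreducible integral equation $\sum n_kc^k=0$. Add to $\Lambda$ the integers of absolute value at most $\max|n_k|$, the powers $c^k$, the terms $n_kc^k$, and the partial sums.

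Suppose that $\delta:\Lambda\to\bC$ satisfies
\begin{equation}\label{eq:der}
\delta(c+c')=\delta(c)+\delta(c'),\qquad\delta(cc')=c\,\delta(c')+c'\delta(c)
\end{equation}
whenever the arguments lie in $\Lambda$. Since each $c$ is a simple root of its equation, $\delta=0$.

Take the given lines, the line at infinity, and the lines
\[
u=c,\qquad v=c,\qquad v=u+c,\qquad v=cu\qquad(c\in\Lambda).
\]
The centers of these four pencils and the points $(c,c)$, $(0,c)$, $(1,c)$ are multiple. This gives (1) and (2).

Given a first order deformation, we may assume that it fixes $(0,0)$, $(1,1)$ and the points at infinity of the axes. It then fixes the six lines joining them, and hence the centers of all four pencils. The concurrences at $(c,c)$, $(0,c)$ and $(1,c)$ show that the four lines with parameter $c$ move by the same amount $\delta(c)$. The concurrences at $(c,c+c')$ and $(c,cc')$ give \eqref{eq:der}. So these lines are fixed. Therefore so are the given points, the given lines, and all multiple points.
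\end{proof}

Let $S$ be the blow up of $\bP^2$ at all multiple points. Let $B\subset S$ be the sum of the exceptional curves and the strict transforms of the lines; it has simple normal crossings. A first order deformation of $(S,B)$ blows down to a deformation as in (3), so
\begin{equation}\label{eq:rigid}
H^1(S,\Theta_S(-\log B))=0 .
\end{equation}

Let $\lambda$ run over the triples of concurrent lines. Projection from the common point defines $\pi_\lambda:S\to\bP^1$. The three lines determine three \emph{special fibers} of $\pi_\lambda$, which are reduced and contained in $B$.

Choose $3(d-4)$ distinct primes $e_{jk}\geq7$ not dividing $m$, where $1\leq j\leq d-4$ and $1\leq k\leq3$. By Theorem \ref{thm:mac} and Dirichlet's theorem, there are pairwise non-isomorphic simple groups $\Gamma_\lambda=\mathrm{PSL}_2(\mathbb F_{q_\lambda})$, each of which has generating triples of type $(m,m,m)$ and of all the types $(e_{j1},e_{j2},e_{j3})$. Put $\Gamma=\prod_\lambda\Gamma_\lambda$. A subgroup of $\Gamma$ that surjects onto each factor is all of $\Gamma$. We therefore obtain connected Galois covers
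\begin{itemize}
\item $K_\lambda\to\bP^1$ with group $\Gamma_\lambda$, branched with index $m$ at the three special values of $\pi_\lambda$;
\item $V_j\to\bP^1$ with group $\Gamma$, branched at three points with indices $e_{j1},e_{j2},e_{j3}$.
\end{itemize}
All these curves have genus at least two. Let $\tau:T\to S$ be the normalization of $S$ in the compositum of the pullbacks of the $K_\lambda$. The $\pi_\lambda$ have connected fibers, so the Galois group of $\tau$ is $\Gamma$.

\begin{lemma}\label{lem:cover}
Locally on $S$, the cover $\tau$ is a disjoint union of copies of the cover obtained by taking $m$-th roots of equations of the branches of $B$. In particular $T$ is smooth. The morphism $T\to\prod K_\lambda$ is finite.
\end{lemma}

\begin{proof}
Locally, the pullback of $K_\lambda$ is trivial or extracts an $m$-th root of the equation of a special fiber. So it suffices to see that these equations generate the equations of all branches of $B$ multiplicatively, up to units.

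At a point where two lines meet, use a pencil centered on each of them. At the point where a line meets $E_p$, the pencil centered at $p$ gives the line alone, while the pencil centered at a second multiple point of the line gives the line plus $E_p$. The same pencils work at smooth points of $B$. Finally, no curve of $S$ is contracted by every $\pi_\lambda$, which gives finiteness.
\end{proof}

\begin{definition}
Put $V=V_1\times\dots\times V_{d-4}$ and $Y=(T\times V)/\Gamma$, for the diagonal action.
\end{definition}

Stabilizers in $T$ have exponent dividing $m$, and stabilizers in $V_1$ have order prime to $m$. So the action is free, and $Y$ is a smooth projective variety of dimension $d-2$.

\begin{proposition}\label{prop:Y}
The variety $Y$ contains no rational curves and has no nontrivial automorphisms. Moreover $H^1(Y,\Theta_Y)=H^1(Y,\cO_Y)=0$.
\end{proposition}

\begin{proof}
The surface $T$ and the curves $V_j$ are finite over products of curves of genus at least two. So they carry neither rational curves nor nonzero vector fields. By the K\"unneth formula,
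\begin{align*}
H^1(Y,\Theta_Y)&=H^1(T,\Theta_T)^\Gamma\oplus\bigoplus_jH^1(V_j,\Theta_{V_j})^\Gamma\\
&=H^1(S,\Theta_S(-\log B))\oplus H^1(\bP^1,\Theta_{\bP^1}(-3))^{d-4},
\end{align*}
which vanishes by \eqref{eq:rigid}. Similarly $H^1(Y,\cO_Y)=0$, because $S$ and $\bP^1$ are regular.

To study automorphisms we decompose the tangent bundle, as in \cite{BHPS}. Write $\Theta_Y=\cT_0\oplus\cT_1\oplus\dots\oplus\cT_{d-4}$, where $\cT_0$ comes from $T$ and $\cT_j$ from $V_j$. A homomorphism between two different summands restricts to vector fields on a factor, so it is zero.

The summand $\cT_0$ is indecomposable. Otherwise $\Theta_T$ would be a sum of two $\Gamma$-invariant line bundles. Let $R\subset T$ be an irreducible curve lying over some $E_p$. Its inertia group acts on the tangent and normal directions of $R$ by different characters, so one of the two line bundles restricts to $\Theta_R$. Then $R$ is a leaf of a nonsingular foliation, its normal bundle is flat, and $R^2=0$. But $R$ is contracted by $T\to\bP^2$, so $R^2<0$.

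Hence an automorphism $\psi$ of $Y$ preserves $\cT_0$ and permutes the other summands. Passing to leaves, it induces an automorphism $\bar\psi$ of $S$, and it permutes the fibrations $Y\to V_j/\Gamma=\bP^1$. The multiple fibers of these have the distinct multiplicities $e_{jk}$. So each fibration is preserved, and $\psi$ acts trivially on its base.

The general leaves of $\cT_0$ are copies of $T$, so $\bar\psi$ lifts to $T$. The lift normalizes $\Gamma$, and hence each of the non-isomorphic simple factors $\Gamma_\lambda$. Thus $\bar\psi$ preserves the branch locus of each $\Gamma_\lambda$-cover, namely the union of the three special fibers of $\pi_\lambda$. If a point lies on at least four lines, then by varying the triple we see that $\bar\psi$ preserves each of the corresponding fibers. So $\bar\psi$ commutes with the projection from that point. There are two such points, whence $\bar\psi$ is the identity.

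It follows that $\psi$ is a deck transformation of $Y\to S\times(\bP^1)^{d-4}$. It therefore comes from the normalizer of the diagonal in $\Gamma^{d-3}$. Since $\Gamma$ has trivial center, this normalizer is the diagonal itself, and $\psi$ is the identity.
\end{proof}

\section{The family over $Z$ and its deformations}\label{sec:family}

We now apply Section \ref{sec:base} to the data of Section \ref{sec:cup}. The order of the following choices matters.

\begin{notation}\label{not:choices}
On $S_0$ put $N_1=A_3$, $N_2=A_2$, $N_3=0$, and let $\kappa=\frac13(N_1+N_2+N_3)$. The degrees of $N_1-\kappa$, $N_2-\kappa$, $N_3-\kappa$ on $\ell$ are $-\theta/2$, $0$, $\theta/2$. Call a line \emph{transverse} if it avoids $\Sigma$ and meets $G_1+G_2+D$ transversally at smooth points.
\begin{enumerate}
\item Choose $m\geq7$ such that $mA_1$ and $mA_2$ are integral.
\item Choose a divisor $H_0$ on $S_0$ such that $H_0+N_j-\kappa-\ell$ is ample for $j=1,2,3$. Put $h=H_0\cdot\ell>0$.
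\item Choose a transverse algebraic line $C$, and more than $24mh$ algebraic points on it.
\end{enumerate}
We construct $S$, $T$ and $Y$ from $m$ and $d$, from these points together with $\Sigma$, and from $C$ together with the lines of $G_1+G_2+D$.
\end{notation}

There is a morphism $\sigma:S\to S_0$ blowing up distinct points. We use the same letter for a $\bQ$-divisor on $S_0$ or $S$ and for its pullbacks, except that $C$ will denote the strict transform on $S$. Each $A_i$ becomes integral on $T$. It defines an equivariant line bundle there, and hence a line bundle on $Y$.

\begin{lemma}\label{lem:onY}
\leavevmode
\begin{enumerate}
\item A line bundle on $Y$ numerically equivalent to one of the $\pm A_i$ has no nonzero sections.
\item $H^1(Y,A_i)=H^1(T,A_i)^\Gamma=W_i$ for $i=1,2$, while $H^1(Y,A_3)=0$ and $H^1(Y,-A_i)=0$ for $i=1,2,3$.
\item The cup product $W_1\otimes W_2\to H^2(T,A_3)^\Gamma\subset H^2(Y,A_3)$ is given by the bilinear forms defining $Z$.
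\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition \ref{prop:divisors}(3). For the same reason $H^0(T,A)=0$ when $A$ is one of the $\pm A_i$. The K\"unneth formula then gives $H^1(Y,A)=H^1(T,A)^\Gamma$, and shows that $H^2(T,A)^\Gamma$ is a summand of $H^2(Y,A)$.

At most two branches of the fractional part of $A$ pass through any point of $S_0$. So $\lfloor\sigma^*A\rfloor-\sigma^*\lfloor A\rfloor$ is a reduced $\sigma$-exceptional divisor. Together with \eqref{eq:floor} this gives
\[
H^j(T,A)^\Gamma=H^j(S_0,\lfloor A\rfloor).
\]
This isomorphism is induced by the inclusion of the pullback of $\cO(\lfloor A\rfloor)$ in $\cO_T(A)$, so it respects cup products. Now apply Lemma \ref{lem:cohomology} and Proposition \ref{prop:divisors}.
\end{proof}

Consider a bundle $\cE$ with a filtration $\cE^1\subset\cE^2\subset\cE$ whose successive quotients are $N_1,N_2,N_3$. The extensions $\cE^2$ and $\cE/\cE^1$ have classes $w_1\in H^1(A_1)$ and $w_2\in H^1(A_2)$. Conversely, given $w_1$, consider the exact sequence
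\begin{equation}\label{eq:ext}
H^1(A_3)\to H^1(\cE^2)\to H^1(A_2)\xrightarrow{\ w_1\cup\ }H^2(A_3).
\end{equation}
It shows that $\cE$ exists exactly when $w_1\cup w_2=0$, and that it is unique when $H^1(A_3)=0$.

We apply this equivariantly on $T\times Z$, twisting $N_1$ by $\cO_Z(1,1)$ and $N_2$ by $\cO_Z(0,1)$, and using the tautological classes. Their product vanishes by Lemma \ref{lem:onY}(3). We obtain an equivariant bundle on $T\times Z$. Its pullback to $T\times V\times Z$ descends to $Y\times Z$. We denote both bundles by $\cE$, and their fibers over $z\in Z$ by $\cE_z$.

\begin{definition}
Let $\cX=\bP(\cE)\to Z$ be the family obtained from the bundle on $Y\times Z$. Its fibers $X_z=\bP(\cE_z)$ are smooth projective $d$-folds.
\end{definition}

\begin{theorem}\label{thm:open}
For every closed point $z\in Z$, the family $\cX\to Z$ is a universal deformation of $X_z$. If $\psi:X_z\to X_{z'}$ is an isomorphism, then $z=z'$ and $\psi$ is the identity. Consequently any polarization of the family defines an open immersion $Z\to\cM_d$.
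\end{theorem}

\begin{proof}
Let $X_R$ be a deformation of $X_z$ over a local Artinian algebra $R$. The projection $\rho:X_z\to Y$ satisfies $\rho_*\cO=\cO$ and $R^1\rho_*\cO=0$. So $\rho_*\cO_{X_R}$ defines a deformation of $Y$, to which $X_R$ maps smoothly. By Proposition \ref{prop:Y} this deformation is uniquely trivial.

Since $H^1(X_z,\cO)=0$, a line bundle has at most one lift to $X_R$. The relative canonical bundle and $\rho^*\det\cE_z$ both lift, so $3\xi$ lifts. The obstructions to lifting are additive and lie in complex vector spaces, so $\xi$ lifts too. Thus $X_R=\bP(\cE_R)$ for a deformation $\cE_R$ of $\cE_z$, unique up to isomorphism.

The filtration of $\cE_z$ is a section of its flag bundle. The normal bundle of this section is filtered by $-A_1,-A_2,-A_3$, so it has $H^0=H^1=0$ by Lemma \ref{lem:onY}. Hence the filtration extends uniquely to $\cE_R$. Its quotients are trivial deformations of the $N_j$, because $H^1(Y,\cO_Y)=0$. We obtain classes $w_i\in W_i\otimes R$, well defined up to units and nonzero modulo the maximal ideal, with $w_1\cup w_2=0$. By \eqref{eq:ext} they determine $\cE_R$. By Lemma \ref{lem:onY}(3), such pairs up to units are exactly the $R$-points of $Z$ centered at $z$. This proves the first statement.

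Since $Y$ has no rational curves, $\psi$ descends to an automorphism of $Y$, which is trivial. So $\psi$ comes from an isomorphism $\cE_z\cong\cE_{z'}\otimes M$, where $M^{3}$ is trivial. By Lemma \ref{lem:onY}(1) this isomorphism respects the filtrations. Hence $M$ is trivial, the extension classes are proportional, and $z=z'$. The isomorphism acts on the three quotients by scalars, which agree because $w_1$ and $w_2$ are nonzero. After subtracting this scalar, it vanishes by Lemma \ref{lem:onY}(1). So $\psi$ is the identity.

A polarization of the family extends over all deformations of $X_z$, and does so uniquely. The morphism $Z\to\cM_d$ is therefore \'etale. The projections of $Z\times_{\cM_d}Z$ to $Z$ are \'etale and bijective on closed points, so they are isomorphisms. Thus $Z\to\cM_d$ is an \'etale monomorphism, that is, an open immersion.
\end{proof}

\section{$Z$ as a connected component of $\cM_d$}\label{sec:closed}

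It remains to find a polarization for which $Z$ is closed in $\cM_d$. We begin by showing that our bundles are stable along lines.

For a transverse line $C'$, let $\widetilde C'$ be the normalization of the preimage in $T$ of its strict transform. It may be disconnected, and its quotient by $\Gamma$ is $C'$. We divide degrees on $\widetilde C'$ by the degree of $\widetilde C'\to C'$.

\begin{lemma}\label{lem:stable}
Let $\mathcal F$ be the restriction of $\cE_z$ or of $\cE_z^\vee$ to $\widetilde C'$. If an equivariant line bundle $M$ has a nonzero equivariant map to $\mathcal F$, then $\deg M<\frac13\deg\mathcal F$. In particular, $\cE_z$ is semistable on each component of $\widetilde C'$.
\end{lemma}

\begin{proof}
For $i=1,2$ the coordinate $x_i$ maps $C'$ isomorphically to $\bP^1$. So the restriction $H^1(S_0,A_i^\circ)\to H^1(C',A_i^\circ|_{C'})$ is bijective. By Lemma \ref{lem:cohomology}, the class $w_i$ has nonzero image in $H^1(C',\lfloor A_i\rfloor|_{C'})$. By transversality and \eqref{eq:floor}, this group is $H^1(\widetilde C',A_i)^\Gamma$.

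Suppose first that $\mathcal F$ is the restriction of $\cE_z$. Let $j$ be minimal such that $M$ maps into the $j$-th step of the filtration. Then $M\cong N_j(-\Delta)$, where $\Delta$ is pulled back from an effective $\bQ$-divisor on $C'$. If $j=1$, then $\deg M-\frac13\deg\mathcal F\leq-\theta/2$.

If $j>1$, the extension of $N_j$ by $N_{j-1}$ splits equivariantly after pullback to $M$. So $w_{j-1}$ maps to zero in $H^1(C',\lfloor A_{j-1}|_{C'}+\Delta\rfloor)$. This forces $\lfloor A_{j-1}|_{C'}+\Delta\rfloor\neq\lfloor A_{j-1}|_{C'}\rfloor$. Proposition \ref{prop:divisors}(1) then gives $\deg\Delta\geq\theta$, and again $\deg M-\frac13\deg\mathcal F\leq\theta/2-\theta<0$.

The dual bundle has a filtration of the same kind, with $w_1$ and $w_2$ exchanged, and the same argument applies to it. The last statement follows because the Harder--Narasimhan filtration is equivariant and the rank is three.
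\end{proof}

Let $E_1,\dots,E_\nu\subset S$ be the exceptional curves over the multiple points of $C$. Then
\begin{equation}\label{eq:line}
\ell\sim C+E_1+\dots+E_\nu,\qquad\nu>24mh .
\end{equation}
Put $\delta=h/\nu$ and
\[
H_1=H_0-\delta\sum E_i\equiv(H_0-\delta\ell)+\delta C .
\]
We have $H_1\cdot C=0$ and $H_1\cdot E_i=\delta<1/(24m)$.

\begin{lemma}\label{lem:nef}
For every $z$, the twisted bundle $\cE_z\langle H_1-\kappa\rangle$ is nef on $T$, and hence on $Y$.
\end{lemma}

\begin{proof}
Its successive quotients have classes $(H_0+N_j-\kappa-\delta\ell)+\delta C$, and the first term is nef by the choice of $H_0$. So the bundle is nef on every curve not lying over $C$. On a curve over $C$ it has degree zero and is semistable by Lemma \ref{lem:stable}, so it is nef there too.
\end{proof}

Let $H$ be the sum of $H_1$ and a small rational multiple of an ample divisor on $Y$. We take the multiple so small that, on $T\times V$:
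\begin{enumerate}
\item[(a)] $H$ has degree less than $1/4$ on the curves obtained by varying the coordinate in one factor $V_j$;
\item[(b)] if $R\subset T$ is an irreducible curve lying over $C$ or over some $E_i$, with degree $e_R$, then $H\cdot(R\times\{v\})<e_R/(12m)$.
\end{enumerate}
By Lemma \ref{lem:nef}, the class $\xi+H-\kappa$ is ample on every $X_z$. We polarize $\cX\to Z$ by a multiple of it.

\begin{theorem}\label{thm:closed}
With this polarization, the image of $Z$ in $\cM_d$ is closed.
\end{theorem}

\begin{proof}
Let $\cX'\to U$ be a polarized family over a smooth connected curve, and suppose that over $U^*=U\setminus\{0\}$ it is pulled back from $Z$. It suffices to show that the same holds over $U$. Since $Z$ is projective, $U^*\to Z$ extends to $U$. Let $z$ be the image of $0$, and let $\cE_U$ be the pullback of $\cE$ to $Y\times U$.

\smallskip
\emph{Step 1: the limit is a projective bundle.} The total space $\cX'$ is smooth and $Y$ has no rational curves. So the projection to $Y$ extends to all of $\cX'$ \cite[Section 1.1]{KM}, and we get $f:\cX'\to Y\times U$. The line bundle $\xi$ also extends. The polarization is numerically a positive multiple of $\xi+H-\kappa$ on the general fiber, hence on the special fiber. So $\xi$ is ample on the fibers of $f$.

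In the cohomology of the general fiber of $\cX'\to U$, the Grothendieck relation expresses $\xi^3$ as a sum of multiples of classes of positive degree pulled back from $Y$. The same relation holds on the special fiber. Thus $\xi^3=0$ on each fiber of $f$, so these fibers have dimension two.

We now argue as in \cite[Lemma 2.12]{Fuj}. The map $f$ is equidimensional between smooth varieties, so it is flat with Cohen--Macaulay fibers. On each fiber $\xi^2=1$, so the fiber is integral. Also $h^0(\xi)\geq3$ on it, by semicontinuity. A projective variety of dimension $k$ with an ample line bundle of degree one having $k+1$ independent sections is $(\bP^k,\cO(1))$ \cite{KO}. Therefore $\cX'=\bP(\cE')$, where $\cE'=f_*\xi$, and $\cE'_0\langle H-\kappa\rangle$ is ample.

\smallskip
\emph{Step 2: comparing the two limits.} The bundles $\cE_U$ and $\cE'$ are isomorphic over $U^*$. Shrink $U$, and multiply the isomorphism by a power of a local parameter. We obtain $\varphi:\cE_U\to\cE'$ whose restriction $\varphi_0:\cE_z\to\cE'_0$ is nonzero. If $\varphi_0$ has generic rank three, then its determinant is a nonzero section of a numerically trivial line bundle. In that case $\varphi$ is an isomorphism, and we are done.

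Suppose instead that the generic rank is $k\in\{1,2\}$. We work on $T\times V$. Let $M\subset\bigwedge^k\cE'_0$ be the saturation of the image of $\bigwedge^k\varphi_0$. It is an equivariant line bundle, and its inclusion vanishes only in codimension at least two. Write $\overline M=M-k\kappa$.

Let $R$ be a smooth curve on which the inclusion is nonzero. The twisted bundle $(\bigwedge^k\cE'_0)\langle kH-k\kappa\rangle$ is ample, of rank three and degree $3kH\cdot R$ on $R$. Its quotient by the saturation of $M|_R$ has positive degree. Therefore
\begin{equation}\label{eq:bound}
\overline M\cdot R<2k\,H\cdot R\leq4\,H\cdot R .
\end{equation}

\smallskip
\emph{Step 3: $M$ comes from $T$.} By (a) and \eqref{eq:bound}, $M$ has non-positive degree in each direction $V_j$. On a general slice $\{t\}\times V$ the bundle $\cE_z$ is trivial, so $M$ has a nonzero section there. By semicontinuity it has one on every slice, and so it is trivial on every slice. Thus $M$ is pulled back from an equivariant line bundle on $T$. This bundle is given by a $\bQ$-divisor on $S$ whose denominators divide $m$. In particular, we may regard $3m\overline M$ as an integral divisor class on $S$.

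\smallskip
\emph{Step 4: a contradiction.} Let $R\subset T$ be as in (b); it is smooth by Lemma \ref{lem:cover}. The inclusion of $M$ does not vanish along the divisor $R\times V$. So \eqref{eq:bound} applies to $R\times\{v\}$ for general $v$, and gives
\[
\overline M\cdot C<\frac1{3m},\qquad\overline M\cdot E_i<\frac1{3m}\quad(1\leq i\leq\nu).
\]
These numbers lie in $\frac1{3m}\mathbb Z$, so none of them is positive. By \eqref{eq:line}, $\overline M\cdot\ell\leq0$.

On the other hand, there is a nonzero equivariant map $\bigwedge^k\cE_z\to M$ on $T$. Its dual maps $M^{-1}$ to $\cE_z^\vee$ if $k=1$, and to $\cE_z\otimes(\det\cE_z)^{-1}$ if $k=2$. Restricting over a general line and applying Lemma \ref{lem:stable}, we find $\overline M\cdot\ell>0$. This contradiction completes the proof.
\end{proof}

\subsection{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{main2}]
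By Theorems \ref{thm:open} and \ref{thm:closed}, the connected scheme $Z$ is open and closed in $\cM_d$. The statement on universal deformations is part of Theorem \ref{thm:open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $X^{(r+1)}=\bP^d$, and argue by descending induction. Suppose that $X^{(i+1)}$ is a smooth connected projective $d$-fold defined over $\Qbar$. By Theorem \ref{main2} it is isomorphic to a connected component of $\cM_d$. Every such component is defined over $\Qbar$ and has a $\Qbar$-point. Let $(X^{(i)},L^{(i)})$ be the polarized manifold given by such a point.

Then $X^{(i)}$ is defined over $\Qbar$, and $X^{(i+1)}$ is the moduli space of $(X^{(i)},L^{(i)})$. Since the family is a universal deformation, $H^1(X^{(i)},\Theta_{X^{(i)}})$ is a tangent space of $X^{(i+1)}$, and so has dimension $d$.
\end{proof}

\begin{remark}
The chains of Theorem \ref{main1} have any prescribed finite length. We do not know whether there is an infinite chain of non-rigid moduli spaces, or a non-rigid polarized manifold that is isomorphic to its own moduli space.
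\end{remark}

\end{document}
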